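\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}

\title[Exotic unknotted tori with one double point]{Real symplectic sums and exotic unknotted tori with one double point in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using equivariant torus surgery, we construct infinitely many smoothly immersed tori in the standard 4-sphere, each with a single double point, that are topologically isotopic to the standard one but pairwise not ambient diffeomorphic. Hence the smooth unknotting conjecture for orientable surfaces fails as soon as one double point is allowed. It follows that the once-stabilized Hopf band in the 4-ball has infinitely many exotic copies. We distinguish the surfaces by their double branched covers.
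\end{abstract}

\maketitle

\section{Introduction}

Two smooth surfaces in a 4-manifold form an \emph{exotic} pair if they are related by an ambient isotopy through homeomorphisms, but by none through diffeomorphisms. The smooth unknotting conjecture predicts that an unknotted orientable surface in $S^4$ belongs to no exotic pair. It is the problem with which Juh\'asz, Miller, and Zemke~\cite{JMZ} open their paper on exotic surfaces in $B^4$.

The conjecture has an evident extension to generically immersed surfaces. Following Conway and Miller~\cite{CM}, call an immersed surface in $S^4$ \emph{standard} if it is obtained from an unknotted orientable surface by adding local double points. We show that the extension is false for the smallest positive number of double points.

\begin{thm}\label{thm:main}
There are infinitely many smoothly immersed tori in the standard $S^4$, each with exactly one transverse double point, that are all topologically isotopic to the same standard immersed torus, but no diffeomorphism of $S^4$ takes one of them to another.
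\end{thm}

By taking mirror images, the double point can be given either sign. Removing a ball about it produces embedded surfaces in $B^4$.

\begin{thm}\label{thm:hopf}
The Hopf link bounds infinitely many properly embedded, smooth, connected, orientable, genus one surfaces in $B^4$ that are all topologically isotopic to the connected sum of a Hopf band and an unknotted torus, but no diffeomorphism of $B^4$ takes one of them to another.
\end{thm}

The isotopies in Theorem~\ref{thm:hopf} are not required to fix $S^3$ pointwise. The surfaces of~\cite{JMZ} are distinguished by starting from a quasipositive surface, which minimizes the smooth genus. In contrast, the model surface in Theorem~\ref{thm:hopf} is smoothly compressible.

Exotic copies of unknotted \emph{non-orientable} surfaces in $S^4$ go back to Finashin, Kreck, and Viro~\cite{FKV}, who obtained them from real structures on Dolgachev surfaces. Their genus was lowered by Finashin~\cite{Finashin}, by Mati\'c, \"Ozt\"urk, Reyes, Stipsicz, and Urz\'ua~\cite{MORSU}, and by Miyazawa~\cite{Miyazawa}. Hoffman and Sunukjian~\cite{HS} found topologically unknotted, smoothly knotted tori in certain 4-manifolds with $b_2\ge |\mathrm{sign}|+6$; see also Torres~\cite{Torres}. Kim and Ruberman~\cite{KR} knotted configurations of intersecting surfaces by a surgery at a double point, using homologically essential surfaces.

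We follow the strategy of~\cite{FKV}, and obtain our tori as the branch sets of involutions on exotic 4-manifolds. Most of the paper is devoted to the following result.

\begin{thm}\label{thm:involutions}
For every $j\in\Z$, there is a closed, oriented, smooth 4-manifold $X_j$, with a smooth involution $\sigma$ and an invariant sphere $S$ of square $-2$, such that the following hold.
\begin{enumerate}
\item The fixed set of $\sigma$ is a torus $F$ that meets $S$ transversely in two points.
\item The sphere $S/\sigma$ has square $-1$, and blowing it down turns $X_j/\sigma$ into the standard $S^4$.
\item The group $\pi_1(X_j\setminus(F\cup S))$ is infinite cyclic.
\item Each $X_j$ is homeomorphic to $\CP\#3\CPb$, and infinitely many of them are pairwise non-diffeomorphic.
\end{enumerate}
\end{thm}

Exotic copies of $\CP\#3\CPb$ are due to Akhmedov and Park~\cite{AP} and Baldridge and Kirk~\cite{BK}, and an infinite family to Fintushel, Park, and Stern~\cite{FPS}. Our manifolds are variants of those in~\cite{BK} and~\cite{FPS}, and part~(4) is an application of~\cite{FPS}. What is new is an arrangement of the surgeries for which parts (1)--(3) hold as well.

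We build $X_j$ in Section~\ref{sec:sum} from three surgered 4-tori, which are described in Section~\ref{sec:blocks} and are arranged in a cycle. Parts (2) and (3) ask for opposite signs in the surgeries. With one sign, the quotient of a surgered 4-torus is $S^1\times S^3$. With the other, the fundamental group is easy to collapse, but the quotient is the result of surgery on a nontrivial twist-spun knot. We use the first sign once and the second twice. This is enough to recognize the quotient in Section~\ref{sec:quotient}, and to compute the knot group in Section~\ref{sec:group}. The latter computation adapts the cyclic commutator argument of~\cite{FPS} to the complement of the fixed set.

For topological isotopy, we use the classification of Conway and Miller~\cite{CM}, which builds on work of Conway and Powell~\cite{CP}. It reduces the problem to computing an equivariant intersection form, which we do in Section~\ref{sec:top}.

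It is natural to ask whether the double point can be removed. We have not been able to do this, and the conjecture for embedded surfaces is not settled here. The double point comes from a conjugate pair of blow-ups, which corrects the self-intersection of the surface along which we sum. An embedded torus detected in the same way would have an exotic $S^2\times S^2$ as its double branched cover.

\section{Equivariant surgery on the 4-torus}\label{sec:blocks}

\subsection{The blocks}

Let $E=\R^2/\Z^2$, with coordinates $(\xi,\theta)$ and origin $o$. We write
\[
r(\xi,\theta)=(\theta,\xi)\quad\text{and}\quad w=\xi-\theta\in\R/\Z .
\]
The fixed set of the reflection $r$ is the circle $\rho=\{w=0\}$. In the complex coordinate $z=(\xi+\theta)+i(\xi-\theta)$, the map $r$ is conjugation. Let $D=\{|z|\le 1/10\}$ and $E^\circ=E\setminus\Int(D)$. We use the following curves in $E^\circ$:
\[
x=\{\theta=\tfrac12\},\quad y=\{\xi=\tfrac12\},\quad e=\{\xi+\theta=\tfrac12\},\quad \beta=\{w=\tfrac16\}.
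\]
Let $*=(\frac1{12},-\frac1{12})\in\beta$, and let $a$ and $b$ be the straight loops at $*$ in the directions of $\xi$ and $\theta$, respectively. Paths are composed from left to right. Then $\beta=ba$ in $\pi_1(E^\circ,*)$, since the triangle in $\R^2$ bounded by these three paths misses the lifts of $D$. The loops $a$ and $b$ cross $\rho$ once, while $\beta$ misses $\rho$.

The involution $\tau(p,w)=(r(p),-w)$ of $E\times\R/\Z$ preserves the link
\[
L=(x\times\{\tfrac13\})\cup(e\times\{\tfrac12\})\cup(y\times\{\tfrac23\}).
\]
It exchanges the outer components, and is a strong inversion of the middle one. The three levels of $L$ cut $[\frac16,\frac56]$ into four intervals. Let $a_k$ and $b_k$ be the copies of $a$ and $b$ over the $k$th interval, based along $\{*\}\times[\frac16,\frac56]$. They generate the fundamental group of $(E^\circ\times[\frac16,\frac56])\setminus L$. Pushing them across the levels gives
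\begin{equation}\label{eq:crossing}
\begin{aligned}
a_2&=a_1, &\qquad a_3&=na_2, &\qquad a_4&=(m')^{-1}a_3,\\
b_2&=b_1m, & b_3&=nb_2, & b_4&=b_3,
\end{aligned}
\end{equation}
where $m$, $n$, and $m'$ are meridians of the three components. Here $m$ is based along the final segment of $b$, while $n$ and $m'$ are based along initial segments of $a$. With the same basings, the longitudes given by the level surfaces are $a_1$, $\ell:=a_2b_2^{-1}$, and $b_3$, respectively.

\begin{define}
Let $(\eps,j)$ be either $(-1,0)$, or $(1,j)$ with $j\in\Z$. Let $N$ be the result of the Dehn surgery on $L\subset E\times\R/\Z$ that imposes the relations
\begin{equation}\label{eq:surgery}
m=a_1^{\eps},\qquad n^{j+1}\ell^{j}=1,\qquad m'=b_3^{\eps}.
\end{equation}
We write $Y\subset N$ for the result of the same surgery on $E^\circ\times[\frac16,\frac56]$. The \emph{block} with parameters $(\eps,j)$ is $Z(\eps,j)=N\times\R/\Z$.
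\end{define}

By~\eqref{eq:crossing}, the map $\tau$ takes $(m,a_1)$ to $(m',b_3)$ in homology, so it exchanges the two outer slopes. A strong inversion extends over every Dehn filling, and the quotient of the new solid torus is a ball. Hence $\tau$ extends to $N$. Extend $w$ over the new solid tori, with values in $(\frac14,\frac34)$, so that $w\circ\tau=-w$. We equip the block $Z=Z(\eps,j)$ with the involution
\[
\sigma(p,\theta)=(\tau(p),\theta+w(p)).
\]

Use $(w,\theta)$ as coordinates on the second factor of $E\times E$. Then $Z$ is obtained from $E\times E$ by surgery on the tori $L\times\R/\Z$, and $\sigma$ extends $r\times r$. The surgeries miss $(E\times D)\cup(D\times E)$. We call $E\times\{o\}$ the \emph{fiber} and $\{o\}\times E$ the \emph{section} of $Z$. A fixed point of $\tau$ has $w\in\{0,\frac12\}$, so the fixed set of $\sigma$ is $\rho\times\rho$.

\subsection{Fundamental groups}

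Let $Z^\circ\subset Z$ be the surgered copy of $E^\circ\times E^\circ$. Choose a basepoint in $\{*\}\times E^\circ$ with $w=\frac16$ or $w=\frac56$. Write $H$ for the image of $\pi_1(\{*\}\times E^\circ)$ in each of the groups below.

\begin{lem}\label{lem:block-group}
The following hold.
\begin{enumerate}
\item The group $\pi_1(Z^\circ\setminus(\rho\times\rho))$ is generated by $H$ and the image of $\pi_1(Y)$. This image commutes with the $\theta$-circle of the second factor.
\item If $\eps=1$, then this image is generated by the loop $\beta$ in the first factor, together with one conjugate of it by an element of $H$.
\item The groups $\pi_1(Z^\circ)$ and $\pi_1(Z)$ are normally generated by $H$.
\end{enumerate}
\end{lem}

\begin{proof}
The part $\{w\neq0\}$ of $Z^\circ$ deformation retracts onto $Y\times\R/\Z$. The hypersurface $\{w=0\}$ in $Z^\circ\setminus(\rho\times\rho)$ is the product of $E^\circ\setminus\rho$ and an arc, and so is connected. This gives~(1).

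For (2), equations~\eqref{eq:crossing} and~\eqref{eq:surgery} show that the copies of $\beta$ at the two ends of $Y$ are
\[
b_1a_1=b_2\quad\text{and}\quad b_4a_4=a_3 .
\]
Put $\nu=n\ell=a_3b_2^{-1}$. Since $n$ and $\ell$ commute, the middle surgery relation gives $n=\nu^{-j}$ and $\ell=\nu^{j+1}$. So the subgroup generated by $b_2$ and $a_3$ contains $n$ and $a_2=\ell b_2$, and therefore every $a_k$ and $b_k$. As $\beta$ misses $\rho$, it can be slid from one end of $Y$ to the other across $\{w=0\}$. Hence its two copies are conjugate by an element of $H$.

For (3), the loops $a$ and $b$ can also be slid across $\{w=0\}$ once $\rho\times\rho$ is filled in. Modulo $H$, we thus have $a_4=a_1$ and $b_4=b_1$. If $\eps=1$, then $a_4=b_3^{-1}a_3=b_2^{-1}a_1$. Thus $b_2=1$, and we conclude by~(2). If $(\eps,j)=(-1,0)$, then $n=1$ and $a_4=b_2a_1$, so again $b_2=1$. Then $b_1=b_4=1$, and $a_1=b_2^{-1}b_1=1$. Finally, $\pi_1(Z)$ is a quotient of $\pi_1(Z^\circ)$.
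\end{proof}

\subsection{Quotients}

The images of the fiber and the section in $Z/\sigma$ are M\"obius bands. We call their cores the \emph{fiber circle} and the \emph{section circle}.

\begin{lem}\label{lem:block-quotient}
Surgery on the section circle of $Z/\sigma$, with either framing, gives $S^4$. If $(\eps,j)=(-1,0)$, then $Z/\sigma\cong S^1\times S^3$, the section circle generates its fundamental group, and the fiber circle is null-homotopic.
\end{lem}

\begin{proof}
We first identify $N/\tau$. Let $V_1$ and $V_2$ be the quotients of the parts of $N$ obtained from $E\times[-\frac5{12},\frac5{12}]$ and $E\times[\frac5{12},\frac7{12}]$, respectively. Before the surgeries, both are solid tori with meridian $a-b$. The middle surgery replaces a ball in $V_2$ by a ball. The curve $x$ meets $a-b$ once, so it is isotopic to the core of $V_1$. After the surgery, $V_1$ is therefore a solid torus with meridian
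\[
a_1-b_1=(1+\eps)a_2-b_2 .
\]
This meets $a_2-b_2$ once, so $N/\tau\cong S^3$.

Let $C\subset V_2$ be the image of the fixed points of $\tau$ with $w=\frac12$. The double cover $M$ of $S^3$ branched along $C$ is the union of the preimage of $V_2$ in $N$ and two copies of $V_1$. The meridians of these copies are $(1+\eps)a_2-b_2$ and $(1+\eps)b_3-a_3$. If $(\eps,j)=(-1,0)$, this is a genus one splitting of $S^3$. If $\eps=1$, then in $H_1(M)$ we have $b_2=2a_2$, $\ell=-a_2$, and $n=-3a_2$, so $H_1(M)\cong\Z/(4j+3)$. In both cases $H_1(M)$ has odd order, so $C$ is a knot.

The function $2\theta+w\colon Z\to\R/\Z$ is $\sigma$-invariant, and rotation in $\theta$ commutes with $\sigma$. Hence this function makes $Z/\sigma$ a bundle over the circle, whose monodromy is $\theta\mapsto\theta+\frac12$. The monodromy is an involution of a fiber, with quotient $N/\tau$ and branch set $C$. So $Z/\sigma$ is the mapping torus of the covering involution of $M$.

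The section circle is the orbit of a branch point. By Zeeman~\cite{Zeeman}, its exterior is the exterior of the 2-twist-spin of $C$. Thus one of the two surgeries gives $S^4$. The other gives the Gluck twist of a twist-spun knot, which is $S^4$ by Gordon~\cite{Gordon}.

When $M=S^3$, the mapping torus is $S^1\times S^3$. The section circle maps to the base with degree one, and the fiber circle maps to a point.
\end{proof}

\section{Real symplectic sums}\label{sec:sum}

Let $E_1$, $E_2$, and $E_3$ be copies of $E$. We use the blocks
\[
Z_1=Z(-1,0),\qquad Z_2=Z(1,j),\qquad Z_3=Z(1,0),
\]
built from $E_1\times E_2$, $E_2\times E_3$, and $E_3\times E_1$, respectively.

\subsection{A real surface of genus two}

Let $\chi\colon[0,\infty)\to[0,1]$ be a smooth, non-increasing function that equals one near zero and is supported in $[0,\frac1{20}]$. Fix a very small $c>0$. Resolve the intersection of the fiber and the section of $Z_1$ by the equation
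\[
z_1z_2=c\,\chi(|z_1|)\,\chi(|z_2|)
\]
in $D\times D$. We obtain an invariant surface $\Sigma\subset Z_1$ of genus two and square two. The circle $|z_1|=|z_2|=\sqrt c$ cuts it into invariant halves
\[
\Sigma_1\supset E_1^\circ\times\{o\}\quad\text{and}\quad\Sigma_2\supset\{o\}\times E_2^\circ ,
\]
each obtained from $E^\circ$ by adding a collar. The fixed set of $\sigma|_\Sigma$ is a single circle $\Sigma_\R$, which is non-separating in $\rho\times\rho$. We record one more property:
\begin{equation}\label{eq:graph}
\text{over $E_2\setminus\{o\}$, the surface $\Sigma$ is the graph of a map to $\Int(D)\subset E_1$.}
\end{equation}

The complex line spanned by $(1,1)$ is transverse to $\Sigma$, except at the conjugate points
\[
p_\pm=\pm(-i\sqrt c,\,i\sqrt c).
\]
The normal component of the constant vector field $(1,1)$ has simple holomorphic zeros at these points. Blow up $Z_1$ at $p_+$ and $p_-$. The involution lifts, and $(1,1)$ induces an equivariant framing of the proper transform of $\Sigma$.

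Using this framing, choose a thin tubular neighborhood $\Sigma\times\Delta$ of the proper transform, where $\Delta=\{|\zeta|\le\eta\}\subset\C$, on which $\sigma(p,\zeta)=(\sigma(p),\bar\zeta)$. We arrange that the disks $\{p_\pm\}\times\Delta$ lie in the exceptional spheres, and that
\begin{equation}\label{eq:pushoff}
(p,\zeta)=p+(\zeta,\zeta)\quad\text{for $p$ outside small disks about $p_\pm$.}
\end{equation}

\subsection{The manifolds $X_j$}

Let
\[
A=(Z_1\#2\CPb)\setminus(\Sigma\times\Int(\Delta)).
\]
Perform the surgeries of $Z_2$ in $\Sigma_2\times E_3$, and those of $Z_3$ in $E_3\times\Sigma_1$. This turns $\Sigma\times E_3$ into a manifold $Z_{23}$, which is the sum of $Z_2$ along its section and $Z_3$ along its fiber. Let
\[
B=Z_{23}\setminus(\Sigma\times\Int(D)).
\]

\begin{define}
The manifold $X_j$ is $A\cup B$, glued by the identity of $\Sigma$ times the map $\partial D\to\partial\Delta$ given by $z\mapsto-10\eta\bar z$. The involutions of $A$ and $B$ combine to an involution $\sigma$ of $X_j$.
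\end{define}

The fixed set $F$ is obtained from $\rho\times\rho$ by replacing the annulus $\Sigma_\R\times(\Delta\cap\R)$ with the annulus $\Sigma_\R\times(E_3^\circ\cap\rho)$, using the identity of $\Sigma_\R$ at both ends. Hence $F$ is a torus.

Consider the invariant arc
\[
\gamma=\{(\sqrt c\,e^{i\phi},\sqrt c\,e^{-i\phi}):|\phi|\le\pi/2\}\subset\Sigma
\]
that joins $p_+$ and $p_-$. Let $S$ be the union of the annulus $\gamma\times\partial\Delta$ and the two disks in which the exceptional spheres meet $A$, with corners rounded equivariantly. It is an invariant sphere of square $-2$. It meets $F$ in the two points $(\gamma\cap\Sigma_\R)\times\{\pm\eta\}$, where its tangent plane is the $(-1)$-eigenspace of $\sigma$. This proves part~(1) of Theorem~\ref{thm:involutions}. Note also that
\begin{equation}\label{eq:numbers}
\chi(X_j)=6\quad\text{and}\quad\mathrm{sign}(X_j)=-2 .
\end{equation}

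\section{The quotient}\label{sec:quotient}

We write $Q=X_j/\sigma$, $\bar F=F/\sigma$, and $\bar S=S/\sigma$.

\begin{prop}\label{prop:quotient}
Blowing down $\bar S\subset Q$ gives the standard $S^4$.
\end{prop}

\begin{proof}
Let $P_1\subset Z_1/\sigma$ and $P_{23}\subset Z_{23}/\sigma$ be the quotients of invariant tubular neighborhoods of $\Sigma$. Each is a disk bundle over $\Sigma/\sigma$, which is the boundary sum of two M\"obius bands. Hence each is a copy of $\natural_2\,S^1\times B^3$, with spine consisting of the cores $\kappa_i$ of $\Sigma_i/\sigma$ for $i\in\{1,2\}$ and an arc joining them.

The manifold $A$ is obtained from the exterior of $\Sigma$ in $Z_1$ by attaching $(-1)$-framed 2-handles along the meridians over $p_+$ and $p_-$. So $A/\sigma$ is obtained from $(Z_1/\sigma)\setminus\Int(P_1)$ by attaching one 2-handle. Its attaching circle bounds the disk $(\gamma\times\partial\Delta)/\sigma$ in the boundary, and this disk and the core of the handle form $\bar S$. Blowing down $\bar S$ therefore gives
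\[
Q'=\big((Z_1/\sigma)\setminus\Int(P_1)\big)\cup\big((Z_{23}/\sigma)\setminus\Int(P_{23})\big).
\]
Let $O\subset\Sigma$ be an invariant disk neighborhood of $\gamma$. Over $\Sigma\setminus\Int(O)$, the gluing map is induced by an equivariant map of normal disk bundles. The rest of each of $P_1$ and $P_{23}$ is a 4-ball $(O\times\Delta)/\sigma$. By Cerf's theorem, the gluing map extends to a diffeomorphism $P_1\to P_{23}$.

By Lemma~\ref{lem:block-quotient}, we have $Z_1/\sigma\cong S^1\times S^3$, where $\kappa_1$ is null-homotopic and $\kappa_2$ is a generator. Homotopic graphs in a 4-manifold are isotopic. So the pair $(Z_1/\sigma,P_1)$ is diffeomorphic to $(\partial((P_1\times I)\cup h),P_1\times\{0\})$, where $h$ is a 5-dimensional 2-handle attached along $\kappa_1\times\{1\}$ with some framing. It follows that $Q'$ is obtained from $Z_{23}/\sigma$ by surgery on $\kappa_1$.

Now $Z_{23}/\sigma$ is the union of the exterior of the section circle in $Z_2/\sigma$ and the exterior of the fiber circle in $Z_3/\sigma$. The circle $\kappa_1$ is the section circle of $Z_3/\sigma$, so surgery on it turns $Z_3/\sigma$ into $S^4$ by Lemma~\ref{lem:block-quotient}. The exterior of any circle in $S^4$ is $D^2\times S^2$. Hence $Q'$ is obtained from $Z_2/\sigma$ by surgery on its section circle. By Lemma~\ref{lem:block-quotient} again, $Q'\cong S^4$.
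\end{proof}

We blow down using a tubular neighborhood of $\bar S$ that meets $\bar F$ in two fibers. The image of $\bar F$ is then an immersed torus
\[
T_j\subset S^4
\]
with one transverse double point, and $S^4\setminus T_j\cong Q\setminus(\bar F\cup\bar S)$. The signature formula $\mathrm{sign}(X_j)=2\,\mathrm{sign}(Q)-F\cdot F$ and~\eqref{eq:numbers} give $F\cdot F=0$. Since $Q\cong\CPb$, the torus $\bar F$ is null-homologous.

\section{The knot group}\label{sec:group}

In this section, we compute $G=\pi_1(X_j\setminus(F\cup S))$. Removing $S$ from $A$ deletes the two exceptional disks. So $X_j\setminus(F\cup S)$ is, up to homotopy, the union of
\[
A'=Z_1\setminus(\Sigma\cup(\rho\times\rho))\quad\text{and}\quad B'=B\setminus F
\]
along the connected set $((\Sigma\setminus\gamma)\times\partial\Delta)\setminus F$.

\subsection{Basepoints and generators}

Let $\alpha\subset\Sigma$ be the arc from $\partial E_1^\circ\times\{o\}$ to $\{o\}\times\partial E_2^\circ$ on which
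\[
z_1\in e^{-3\pi i/4}\,\R_{\ge0}\quad\text{and}\quad z_2\in e^{3\pi i/4}\,\R_{\ge0}.
\]
It misses both $\gamma$ and $\Sigma_\R$. Let $p$ be its midpoint, and let $q=i/10\in\partial E_3^\circ$, which is glued to $i\eta\in\partial\Delta$. We take $(p,q)$ as the basepoint.

Let $H_1$, $H_2$, and $H_3$ be the images in $G$ of the fundamental groups of $E_1^\circ\times\{q\}$, $E_2^\circ\times\{q\}$, and $\{p\}\times E_3^\circ$, respectively. The first two are based along $\alpha\times\{q\}$. Both $q\in E_3^\circ$ and the end of $\alpha$ in $E_2^\circ$ lie on the side $w>0$ of $\rho$. For $k\in\{2,3\}$, let $\beta_k\in H_k$ be the class of $\beta\subset E_k^\circ$, based by a short path on this side.

\begin{lem}\label{lem:A}
The image of $\pi_1(A')$ in $G$ is generated by $H_2$ and a subgroup $K$ that contains $H_1$ and commutes with $\beta_2$.
\end{lem}

\begin{proof}
Let $U\subset A'$ be the open set where the coordinate $w$ of the block $Z_1$ is nonzero, and let $K$ be the image of $\pi_1(U)$. The hypersurface $A'\setminus U$ is connected, so $\pi_1(A')$ is generated by $\pi_1(U)$ and any loop crossing it once. Such a loop can be chosen in $E_2^\circ\times\{q\}$.

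By~\eqref{eq:graph}, an isotopy in the direction of $E_1$, supported in $D$, moves the part of $\Sigma$ with $w\neq0$ to the section. Hence $U\simeq Y\times\R/\Z$. By~\eqref{eq:pushoff}, the sets $E_1^\circ\times\{q\}$ and $\alpha\times\{q\}$ lie in $U$, as $\operatorname{Im}z_2\ge\eta$ on them. In particular, $H_1\subset K$. Furthermore, $\beta_2$ is represented by the loop $\{i\eta\}\times\beta$, based inside $U$. This loop is freely homotopic to the circle factor of $U$, so it is central in $\pi_1(U)$.
\end{proof}

\subsection{Collapsing the group}

\begin{prop}\label{prop:group}
The group $G$ is infinite cyclic, generated by $\beta_2$, and $\pi_1(S^4\setminus T_j)\cong\Z$.
\end{prop}

\begin{proof}
The space $B'$ is the union of $Z_2^\circ\setminus(\rho\times\rho)$ and $Z_3^\circ\setminus(\rho\times\rho)$, with collars added, along a connected hypersurface. For $k\in\{2,3\}$, let $K_k\subset G$ be the image of the group $\pi_1(Y)$ of the block $Z_k$. Note that $H_k\subset K_k$. By Lemma~\ref{lem:block-group}(1) and Lemma~\ref{lem:A}, the subgroups $K$, $K_2$, and $K_3$ generate $G$.

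We first show that $\beta_2$ is central. It commutes with $K$, and in particular with $H_1$. It commutes with $\beta_3$ by Lemma~\ref{lem:block-group}(1), applied to $Z_2$. By Lemma~\ref{lem:block-group}(2), applied to $Z_3$, the group $K_3$ lies in the subgroup generated by $\beta_3$ and $H_1$. So $\beta_2$ commutes with $K_3$, and in particular with $H_3$. By Lemma~\ref{lem:block-group}(2), applied to $Z_2$, the group $K_2$ is generated by $\beta_2$ and a conjugate of it by an element of $H_3$. Hence
\[
H_2=K_2=\langle\beta_2\rangle ,
\]
and $\beta_2$ is central.

Next, we show that $G/\langle\beta_2\rangle$ is trivial. We work in this quotient, where $K_2=1$.

In $Z_2^\circ$, slide the loop $a$ of the first factor from one end of $Y$ to the other across $\{w=0\}$. This sweeps out an annulus that meets $F$ once, and both of its boundary components are trivial. So a meridian of $F$ is trivial. As $F\setminus S$ is connected, all meridians of $F$ are trivial.

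The torus $\{*\}\times E_2\subset Z_1$ misses $\rho\times\rho$ and meets $\Sigma$ once. So a meridian of $\Sigma$ bounds $\{*\}\times E_2^\circ$. This surface is homotopic in $A'$ to $\{i\eta\}\times E_2^\circ$, which carries $H_2=1$. So the meridian of $\Sigma$ is trivial as well.

It follows that the map from $\pi_1(A')$ factors through the quotient of $\pi_1(Z_1)$ by the loops in the section. This quotient is trivial by Lemma~\ref{lem:block-group}(3). Thus $K=1$, and in particular $H_1=1$. The same lemma, applied to $Z_3^\circ$, now gives $K_3=1$. Hence $G=\langle\beta_2\rangle$.

Finally, $H_1(S^4\setminus T_j)\cong\Z$ by Alexander duality, and $G$ is the preimage of $2\Z$ under the Hurewicz map. Since $G$ is cyclic, it maps isomorphically to $2\Z$. So the Hurewicz map is injective.
\end{proof}

\subsection{Distinguishing the covers}

We use the following result of Fintushel, Park, and Stern~\cite[Theorem~1]{FPS}, which rests on the gluing formula of Morgan, Mrowka, and Szab\'o. We only state it when the homology groups involved are torsion-free.

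\begin{thm}\label{thm:FPS}
Let $\Theta$ be a null-homologous torus with meridian $n$ in a closed, oriented, smooth 4-manifold $X$. Let $\nu$ be a push-off of an essential simple loop on $\Theta$ that is null-homologous in $X\setminus\Theta$. Let $X_\infty$ be the result of the surgery that kills $\nu$, with core torus $\Theta_\infty$. Suppose that, for some basic class $k$,
\[
\sum_{i\in\Z}\mathrm{SW}_{X_\infty}(k+2i[\Theta_\infty])\neq0 .
\]
Then infinitely many of the manifolds obtained by the surgeries that kill $n\nu^j$, for $j\in\Z$, are pairwise non-diffeomorphic.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:involutions}]
Part (1) was shown in Section~\ref{sec:sum}, and parts (2) and (3) are Propositions~\ref{prop:quotient} and~\ref{prop:group}. The group $G$ is generated by a meridian of $F$, so $X_j$ is simply connected. By~\eqref{eq:numbers} and Freedman's theorem, it is homeomorphic to $\CP\#3\CPb$.

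The surgery tori are products of curves, so they are Lagrangian for product symplectic forms, and their Lagrangian framings are the product framings. When $j=0$, the middle surgery in each block is trivial, and the others are Luttinger surgeries~\cite{ADK}. Hence $Z_1$ and $Z_{23}$ are symplectic, and $\Sigma$ is a symplectic surface in both. After scaling, $X_0$ is a symplectic sum~\cite{Gompf}.

Let $\Theta\subset X_0$ be the middle torus of $Z_2$. It is Lagrangian, so its class has square zero and is orthogonal to the symplectic class. Since $b^+(X_0)=1$, it is null-homologous. Thus $H_1(X_0\setminus\Theta)\cong\Z$ is generated by $n$. Put $\nu=n\ell$. The manifold $X_j$ is obtained by the surgery on $\Theta$ that kills $n\nu^j$. As $H_1(X_j)=0$ for every $j$, the loop $\nu$ is null-homologous in $X_0\setminus\Theta$.

The surgery that kills $\nu$ is a Luttinger surgery. Therefore $X_\infty$ is symplectic, with $H_1(X_\infty)\cong\Z$ and $b^+(X_\infty)=2$. The core $\Theta_\infty$ is Lagrangian, and it is homologically essential because its meridian $\nu$ is null-homologous in its complement. By Taubes~\cite{Taubes1,Taubes2}, the canonical class $k$ has Seiberg--Witten invariant $\pm1$, and no other basic class has the same pairing with the symplectic form. So the sum in Theorem~\ref{thm:FPS} is $\pm1$, which proves part~(4).
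\end{proof}

\section{Topological isotopy}\label{sec:top}

Let $\Lambda=\Z[t^{\pm1}]$, with the involution $\bar t=t^{-1}$, and let
\[
\cH=\begin{pmatrix}0&t-1\\ t^{-1}-1&0\end{pmatrix}.
\]
We need the following special case of a theorem of Conway and Miller~\cite[Theorem~1.1]{CM}.

\begin{thm}\label{thm:CM}
Let $T\subset S^4$ be an immersed torus with one double point, such that $\pi_1(S^4\setminus T)\cong\Z$. If the equivariant intersection form of its exterior is isometric to $\cH\oplus\langle\pm(t-1)(t^{-1}-1)\rangle$, then $T$ is topologically isotopic to the standard torus with one double point of the corresponding sign.
\end{thm}

\subsection{Forms of rank two}

The next lemma is the algebraic statement behind the topological unknotting of embedded tori with knot group $\Z$, which was recently proved by Conway~\cite{Conway}. We include a direct proof.

\begin{lem}\label{lem:rank-two}
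Let $\lambda$ be a Hermitian form on $P=\Lambda^2$. If $\lambda=(t-1)\psi$ for a unimodular sesquilinear form $\psi$, then $\lambda\cong\cH$.
\end{lem}

\begin{proof}
The Hermitian condition says that $\overline{\psi(u,v)}=-t\,\psi(v,u)$. Define an antilinear bijection $J$ of $P$ by $\psi(u,v)=\det(u,Jv)$. There is a unit $d$ such that $\det(Ju,Jv)=d\,\overline{\det(u,v)}$. Then
\[
\det(Ju,J^2v)=d\,\overline{\psi(u,v)}=dt\,\det(Ju,v),
\]
so $J^2=dt$. This scalar commutes with $J$, so it is $\pm1$.

Modulo $t-1$, the map $J$ becomes an integer matrix $J_1$ with $J_1^2=\det(J_1)\,I$. By the Cayley--Hamilton theorem, $J_1$ is a scalar. Hence $J_1=\pm I$, $J^2=1$, and $d=t$. After changing the sign of $\det$ if necessary, we may assume that $J_1=I$.

Let $P^+=\{v:Jv=v\}$ and $P^-=\{v:Jv=tv\}$. Given $v\in P$, write $Jv-v=(t-1)u$. Applying $J$ shows that $u\in P^-$, and then $v-u\in P^+$. So $P=P^+\oplus P^-$ as a module over $\Lambda_0=\Z[t+t^{-1}]$. The summands have equal rank, since $(1+t)P^-\subset P^+$ and $(1+t^{-1})P^+\subset P^-$. Thus $P^+$ is projective of rank two over the polynomial ring $\Lambda_0$, and is free by Seshadri~\cite{Seshadri}.

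On $P/(t+1)P\cong\Z^2$, the map $J$ is an involution of determinant $-1$, and $P^\pm$ maps to its $(\pm1)$-eigenspace. So the image of $P^+$ is infinite cyclic. The kernel of $P^+\to P/(t+1)P$ is $(1+t)P^-$. After an integral change of basis, $P^+$ has a basis consisting of a vector $f$ that maps to a generator of the image, and a vector $(1+t)g$ with $g\in P^-$. The kernel is then spanned over $\Lambda_0$ by $(1+t)(1+t^{-1})f$ and $(1+t)g$. Hence $P^-$ is spanned by $(1+t^{-1})f$ and $g$.

It follows that $f$ and $g$ generate $P$ over $\Lambda$, so they form a basis. Both are isotropic, as $Jf=f$ and $Jg=tg$. So $\psi(f,g)$ is a unit, which we can make equal to one by rescaling $f$.
\end{proof}

\subsection{The equivariant intersection form}

Let $W$ be the exterior of $\bar F$ in $Q$. Its fundamental group is a quotient of $\pi_1(S^4\setminus T_j)$, and $\bar F$ is null-homologous, so $\pi_1(W)\cong\Z$. Let $\lambda$ be the intersection form on $H_2(W;\Lambda)$.

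\begin{lem}\label{lem:minus-one}
There is a class $R\in H_2(W;\Lambda)$ with $\lambda(R,R)=-1$.
\end{lem}

\begin{proof}
For a smooth map $h\colon E_1\to\R/\Z$, consider the torus
\[
R_h=\{(p,w,\theta):p\in E_1,\ w=\sqrt c,\ \theta=h(p)\}\subset Z_1 .
\]
It has square zero. We require that $h$ is constant on $D$, with the value for which $R_h$ passes through $p_+$. By~\eqref{eq:graph}, the torus $R_h$ meets $\Sigma$ only at $p_+$, and does so transversely. So its proper transform is a torus of square $-1$ that lies in $A$ when $\eta$ is small. It is disjoint from $F$ and from its image under $\sigma$, since these lie at $w=0$ and $w=-\sqrt c$.

By Proposition~\ref{prop:group}, the $\theta$-circle $\beta_2$ generates $\pi_1(X_j\setminus F)$. Hence we can choose the homotopy class of $h$ so that every loop on the proper transform is null-homotopic in $X_j\setminus F$. Its image in $W$ is then an embedded torus of square $-1$ that lifts to disjoint copies in the infinite cyclic cover. Let $R$ be the class of one lift.
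\end{proof}

\begin{prop}\label{prop:top}
Every $T_j$ is topologically isotopic to the same standard immersed torus.
\end{prop}

\begin{proof}
By~\cite[Sections~3 and~5]{CP}, the module $H_2(W;\Lambda)$ is free of rank three, and the adjoint of $\lambda$ is injective with cokernel $H_1(\partial W;\Lambda)\cong(\Lambda/(t-1))^2$. By Lemma~\ref{lem:minus-one}, there is an orthogonal splitting
\[
H_2(W;\Lambda)=P\oplus\Lambda R .
\]
The module $P$ is projective of rank two, and finitely generated projective $\Lambda$-modules are free. The adjoint $P\to P^*$ has cokernel $(\Lambda/(t-1))^2$, so its image is $(t-1)P^*$. Hence Lemma~\ref{lem:rank-two} applies, and $\lambda|_P\cong\cH$.

The exterior $W'$ of $T_j$ is obtained from $W$ by removing a neighborhood of the annulus $\bar S\cap W$, whose core is a meridian of $\bar F$. By excision, $H_3(W,W';\Lambda)=0$ and $H_2(W,W';\Lambda)\cong\Z$. So $H_2(W';\Lambda)$ is the kernel of the map $H_2(W;\Lambda)\to\Z$ given by the ordinary intersection number with $\bar S$.

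Both $\bar S$ and the image of $R$ generate $H_2(Q)$. So, up to sign, this map sends $v$ to the value of $\lambda(v,R)$ at $t=1$. Its kernel is $P\oplus(t-1)\Lambda R$. Therefore the form of $W'$ is
\[
\cH\oplus\langle-(t-1)(t^{-1}-1)\rangle .
\]
The result follows from Proposition~\ref{prop:group} and Theorem~\ref{thm:CM}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:hopf}}

Let $T_j^\circ\subset B^4$ be obtained from $T_j\subset S^4$ by removing a small ball about the double point. It is an embedded, twice-punctured torus bounding a Hopf link.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:involutions}, there is an infinite set $\mathcal J\subset\Z$ such that the manifolds $X_j$ for $j\in\mathcal J$ are pairwise non-diffeomorphic. By Proposition~\ref{prop:top}, it suffices to distinguish the tori $T_j$ for $j\in\mathcal J$.

Suppose that a diffeomorphism of $S^4$ takes $T_j$ to $T_k$. Choose charts at the double points in which the sheets are the axes of $\C^2$. After an isotopy through diffeomorphisms taking $T_j$ to $T_k$, we may assume that the map is linear near the origin, and then that it is orthogonal. So it restricts to a diffeomorphism $(B^4,T_j^\circ)\to(B^4,T_k^\circ)$.

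Any such diffeomorphism lifts to the double branched covers, which are the exteriors of $S$ in $X_j$ and $X_k$. These have signature $-1$, so the lift preserves orientation. Their boundary is $\mathbb{RP}^3$, and every orientation-preserving diffeomorphism of $\mathbb{RP}^3$ is isotopic to the identity~\cite{Bonahon}. Hence the lift extends to a diffeomorphism $X_j\to X_k$. For $j$, $k\in\mathcal J$, this forces $j=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
We have just seen that the pairs $(B^4,T_j^\circ)$ for $j\in\mathcal J$ are pairwise non-diffeomorphic. Let $T$ be the standard immersed torus of Proposition~\ref{prop:top}. Then $T^\circ$ is the connected sum of a Hopf band and an unknotted torus.

An orientation-preserving homeomorphism $(S^4,T_j)\to(S^4,T)$ provides two cone neighborhoods of the double point of $T$. After shrinking one radially, we may assume that they are nested. By the annulus theorem, the region between them is $S^3\times I$, and $T$ meets it in a locally flat concordance between Hopf links. The two cone structures can be nested alternately, so both ends of the complement of this concordance include as homotopy equivalences. In particular, its fundamental group is $\Z^2$.

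Conway and Miller~\cite[Appendix]{CM} proved that any two concordances between Hopf links with group $\Z^2$ are homeomorphic. So this concordance is a product, and there is an orientation-preserving homeomorphism $(B^4,T_j^\circ)\to(B^4,T^\circ)$. Its restriction to $S^3$ is isotopic to the identity, and hence so is the homeomorphism itself, by the Alexander trick.
\end{proof}

\begin{thebibliography}{MORSU}

\bibitem[AP]{AP} A. Akhmedov and B. D. Park, \emph{Exotic smooth structures on small 4-manifolds}, Invent. Math. 173 (2008).

\bibitem[ADK]{ADK} D. Auroux, S. K. Donaldson, and L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003).

\bibitem[BK]{BK} S. Baldridge and P. Kirk, \emph{A symplectic manifold homeomorphic but not diffeomorphic to $\CP\#3\CPb$}, Geom. Topol. 12 (2008).

\bibitem[Bon]{Bonahon} F. Bonahon, \emph{Diff\'eotopies des espaces lenticulaires}, Topology 22 (1983).

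\bibitem[Con]{Conway} A. Conway, \emph{Unknotting orientable surfaces}, arXiv:2609.06544.

\bibitem[CM]{CM} A. Conway and A. N. Miller, \emph{Immersed surfaces with knot group $\Z$}, arXiv:2410.04635.

\bibitem[CP]{CP} A. Conway and M. Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom. Topol. 27 (2023).

\bibitem[Fin]{Finashin} S. Finashin, \emph{Exotic embeddings of $\#6\mathbb{RP}^2$ in the 4-sphere}, Proceedings of the G\"okova Geometry-Topology Conference 2008.

\bibitem[FKV]{FKV} S. Finashin, M. Kreck, and O. Viro, \emph{Exotic knottings of surfaces in the 4-sphere}, Bull. Amer. Math. Soc. 17 (1987).

\bibitem[FPS]{FPS} R. Fintushel, B. D. Park, and R. J. Stern, \emph{Reverse engineering small 4-manifolds}, Algebr. Geom. Topol. 7 (2007), 2103--2116.

\bibitem[Gom]{Gompf} R. E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

\bibitem[Gor]{Gordon} C. McA. Gordon, \emph{Knots in the 4-sphere}, Comment. Math. Helv. 51 (1976).

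\bibitem[HS]{HS} N. Hoffman and N. Sunukjian, \emph{Null-homologous exotic surfaces in 4-manifolds}, arXiv:1310.1838.

\bibitem[JMZ]{JMZ} A. Juh\'asz, M. Miller, and I. Zemke, \emph{Transverse invariants and exotic surfaces in the 4-ball}, Geom. Topol. 25 (2021).

\bibitem[KR]{KR} H. J. Kim and D. Ruberman, \emph{Double point surgery and configurations of surfaces}, J. Topol. 4 (2011).

\bibitem[MORSU]{MORSU} G. Mati\'c, F. \"Ozt\"urk, J. Reyes, A. I. Stipsicz, and G. Urz\'ua, \emph{An exotic $5\mathbb{RP}^2$ in the 4-sphere}, preprint (2023).

\bibitem[Miy]{Miyazawa} J. Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, preprint (2023).

\bibitem[Ses]{Seshadri} C. S. Seshadri, \emph{Triviality of vector bundles over the affine space $K^2$}, Proc. Nat. Acad. Sci. U.S.A. 44 (1958).

\bibitem[Tau1]{Taubes1} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).

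\bibitem[Tau2]{Taubes2} C. H. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).

\bibitem[Tor]{Torres} R. Torres, \emph{Smoothly knotted and topologically unknotted nullhomologous surfaces in 4-manifolds}, arXiv:2005.11696.

\bibitem[Zee]{Zeeman} E. C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965).

\end{thebibliography}

\end{document}
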